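\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\tG}{\widetilde{G}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Chc}{Chc}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
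\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Characters of local theta lifts]{The Cauchy--Harish-Chandra integral and characters of local theta lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the characters of theta lifts for an irreducible dual pair $(G,G')$ over a $p$-adic field, for every $p$. We show that the Cauchy--Harish-Chandra integral of the character of an irreducible representation $\pi$ of $\tG$ converges absolutely, and that it is the character of the Euler--Poincar\'e theta lift of $\pi$. This proves a conjecture of Loke and Przebinda after a necessary correction. No correction is needed if $\pi$ is tempered and $G$ is the smaller member of a type~I pair.
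\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Throughout, $k$ is a finite extension of $\mathbb{Q}_p$ with uniformizer $\varpi$, and $\psi$ is a non-trivial character of $k$. We allow $p=2$. Representations are smooth and complex. We write $\chi_\pi$ for the character of an admissible representation $\pi$, and $i_P$, $r_P$ for normalized parabolic induction and the normalized Jacquet functor. If $K$ is a compact group, then $e_K$ denotes averaging over $K$.

\subsection{}
Let $D$ be $k$, a quadratic extension of $k$ or the quaternion division algebra, with its usual involution $d\mapsto\bar d$. Let $V$ and $V'$ be non-degenerate right $D$-spaces of dimensions $n$ and $n'$, which are $\epsilon$-Hermitian and $(-\epsilon)$-Hermitian respectively. Their isometry groups $G$ and $G'$ form a type~I dual pair in $\Sp(W)$, where $W=V\otimes_DV'$. Type~II pairs are much easier, and we leave them to Section~\ref{sec:II}.

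Let $\omega$ be the oscillator representation of the metaplectic $\bC^\times$-cover $\Mp(W)$ attached to $\psi$. A tilde denotes an inverse image in $\Mp(W)$. A representation or a function is \emph{genuine} if $\bC^\times$ acts on it by the identity character. Small compact open subgroups of $\Sp(W)$ are lifted to $\Mp(W)$ so that $\omega$ is smooth. A \emph{test function} $\Psi$ on $\tG'$ is locally constant, compactly supported modulo $\bC^\times$ and anti-genuine, so that $\omega(\Psi)=\int_{G'}\Psi(g')\omega(g')\,dg'$ is defined.

For a genuine representation $\pi$ of $\tG$ of finite length, we consider the smooth homology groups and their alternating sum
\[
\Theta_i(\pi)=H_i(G,\omega\otimes\pi^\vee),\qquad \EP(\pi)=\sum_i(-1)^i\Theta_i(\pi).
\]
These are admissible representations of $\tG'$, and $\Theta_0(\pi)$ is the big theta lift. Adams, Prasad and Savin \cite{APS} proposed the problem of computing $\EP(\pi)$. They solved it for type~II pairs, and they showed that $\EP$ commutes with parabolic induction. This leaves open the case of elliptic representations.

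\subsection{}
If $G$ is compact, then $\chi_{\Theta_0(\pi)}$ is the integral of $\chi_\omega(gg')\chi_\pi(g^{-1})$ over $G$. In general this integral diverges. Przebinda \cite{Pr} found a substitute for real dual pairs, and Loke and Przebinda \cite{LP1} carried it over to $p$-adic fields. To each regular element $h$ of $\tG$ one attaches a distribution $\Chc_h$ on $\tG'$. If $h$ has compact centralizer in $G$, then $\Chc_h$ is the restriction of $\chi_\omega$ to $h\tG'$. The general definition is in Section~\ref{sec:def}. The \emph{Cauchy--Harish-Chandra integral} of $\pi$ is
\begin{equation}\label{eq:CHC}
\Chc_\pi(\Psi)=\sum_T\frac{1}{|N_G(T)/T|}\int_{T^{\rm reg}}|\det(1-\Ad h\,|\,\fg/\mathfrak t)|\;\chi_\pi(h^{-1})\Chc_h(\Psi)\,dh .
\end{equation}
Here $T$ runs over the centralizers of regular elements of $G$, up to conjugacy. The conjecture of \cite{Pr,LP1} is that $\Chc_\pi$ is the character of $\Theta_0(\pi)$ when $\rank G\le\rank G'$. Character identities of other shapes are known for unitary representations in the stable range \cite{LP2}, and for tempered representations in the equal rank case (due to Gan, see \cite{MSe}).

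\subsection{}
Our main result answers both questions. It needs no assumption on $p$, on $\pi$ or on the sizes of the groups.

\begin{thm}\label{thm:main}
Let $(G,G')$ be an irreducible dual pair and let $\Psi$ be a test function on $\tG'$.
\begin{enumerate}[(i)]
\item There is a genuine locally constant function $f$ on $\tG$, compactly supported modulo $\bC^\times$, whose orbital integral at every regular element $h$ is $\Chc_h(\Psi)$.
\item For every genuine $\pi$ of finite length, \eqref{eq:CHC} converges absolutely and
\[
\Chc_\pi(\Psi)=\sum_i(-1)^i\chi_{\Theta_i(\pi)}(\Psi).
\]
\end{enumerate}
\end{thm}

The terms with $i>0$ cannot be omitted in general (Section~\ref{sec:ex}), but they often vanish. For a type~I pair we set
\[
\eta=\frac{\dim_k\{d\in D\mid \bar d=-\epsilon d\}}{\dim_kD}\quad\text{and}\quad s=\frac{n'-n}{2}+1-\eta .
\]
If the absolute ranks satisfy $\rank G\le\rank G'$, then $s>0$, except for the pairs $(\Sp_{2m},\mathrm O_{2m})$ where $s=0$.

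\begin{cor}\label{cor:main}
Let $(G,G')$ be of type~I and let $\pi$ be irreducible. Then $\Chc_\pi$ is the character of the big theta lift $\Theta_0(\pi)$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\pi$ is tempered and $s>0$;
\item $\pi$ is square integrable and $s\ge0$;
\item $\pi$ is supercuspidal.
\end{enumerate}
\end{cor}

Parabolic subgroups are stabilizers of isotropic flags, so $\mathrm O(1,1)$ has no representations as in (ii) or (iii).

\subsection{}
The proof starts from the method used by Loke, Ma and Savin \cite{LMS} to lift epipelagic representations. They work in the lattice model of a tensor product of lattice functions, where a deep congruence subgroup acts on the vectors supported at $w\in W$ through the moment map of $w$. They use one point of the building, and points $w$ with stable image. We use the whole building, and points $w$ with small image. The moment map shows that $\omega(\Psi)$ takes values in the span of certain finite-dimensional pieces of these lattice models (Proposition~\ref{prop:gen}). The pieces form a projective resolution of their span (Theorem~\ref{thm:res}). For elliptic $h$, the Lefschetz number of $h\Psi$ on this resolution is an orbital integral, and it is also the trace of $\omega(h)\omega(\Psi)$ in a single lattice model (Proposition~\ref{prop:ell}). Descent takes care of the other elements.

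The resolution is modelled on those of Schneider--Stuhler \cite{SS} and Meyer--Solleveld \cite{MSo}. The comparison of traces extends to the non-admissible $\tG$-module $\omega$ the relation between characters and Euler--Poincar\'e functions found in \cite{SS} and \cite{Be}.

\section{Lattice model and moment maps}

\subsection{Lattice model}\label{sec:LM}
The Heisenberg group acts on $\omega$ by operators $\rho(w)$, $w\in W$, with
\[
\rho(w_1)\rho(w_2)=\psi(\tfrac12\inn{w_1}{w_2})\rho(w_1+w_2),\qquad \omega(g)\rho(w)\omega(g)^{-1}=\rho(gw).
\]
We call a lattice $A\subset W$ \emph{isotropic} if $\psi(\frac12\inn AA)=1$. Then $\rho$ is a representation of $A$, and the space $\omega^A$ of fixed vectors has finite dimension. Let $A^\perp$ be the annihilator of $A$ under $\psi(\inn\cdot\cdot)$. The decomposition into eigenspaces of $A$ is
\begin{equation}\label{eq:LM}
\omega=\bigoplus_{u\in W/A^\perp}\omega_u,\qquad \omega_u=\rho(u)\omega^A .
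\end{equation}
Let $p_u$ be the projection onto $\omega_u$. For a sublattice $B$ of $A$, the operator $e_B$ is the sum of the $p_u$ with $u\in B^\perp/A^\perp$. We use the norm on $W$ with unit ball $A^\perp$ and values in $|k|$, and any norm on the Lie algebra $\fg'$.

\subsection{Moment maps}
We identify $W$ with $\Hom_D(V,V')$, on which $(g,g')$ acts by $w\mapsto g'wg^{-1}$. Let $w^\star\colon V'\to V$ be the adjoint of $w$. The moment map $M'(w)=ww^\star\in\fg'$ satisfies $\inn{Yw}{w}=\tr_{D/k}\tr(YM'(w))$ for $Y\in\fg'$ (c.f. \cite[\S6]{LMS}). Note that $w\in w^\star(V')\otimes V'$, and that $M'(w)=0$ if and only if $w^\star(V')$ is totally isotropic.

The next lemma is the computation of \cite[\S8.3]{LMS}, in a form which holds for all $p$.

\begin{lemma}\label{lem:mom}
Let $K'$ be a small compact open subgroup of $G'$. There are constants $c,c'>0$ such that the following holds for $\|u\|\ge1$.
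\begin{enumerate}[(i)]
\item If $Y\in\fg'$ and $\|Y\|\|u\|\le c$, then $\exp Y$ lies in $K'$ and acts on $\omega_u$ by the scalar $\psi(\frac12\inn{Yu}{u})$.
\item If $R$ is an algebraic subgroup of $G'$ and $e_{K'\cap R}\,\omega_u\ne0$, then $|\inn{Yu}{u}|\le c'\|Y\|\|u\|$ for all $Y$ in the Lie algebra of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $c$, the element $g'=\exp Y$ lies in $K'$ and fixes $\omega^A$ pointwise, and $b=g'u-u$ lies in $A$. For $v\in\omega^A$ we get
\[
\omega(g')\rho(u)v=\rho(u+b)v=\psi(\tfrac12\inn bu)\rho(u)v .
\]
Since $|\inn{b-Yu}{u}|=O(c^2)$, this gives (i). In (ii), the scalar in (i) must be $1$ for every $Y$ in the Lie algebra of $R$ with $\|Y\|\|u\|\le c$. The bound follows by scaling $Y$.
\end{proof}

For odd $p$, sharper forms of the next statement are due to Howe, Waldspurger and Pan \cite{MVW,Wa,Pan}.

\begin{prop}\label{prop:gen}
The $\tG$-module $\omega^{K'}$ is finitely generated.
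\end{prop}

\begin{proof}
If $M'(w)=0$, then some $g\in G$ acts by $\varpi$ on $w^\star(V')$, so $gw=\varpi w$. By compactness there are a finite set $\Gamma\subset G$ and $\delta>0$ such that $\min_{g\in\Gamma}\|gw\|<1$ whenever $\|w\|=1$ and $\|M'(w)\|<\delta$.

Put $\omega[j]=\omega^{\varpi^jA}$. Let $j$ be large, let $\|u\|=|\varpi|^{-j}$ and suppose $e_{K'}\omega_u\neq0$. Lemma~\ref{lem:mom} gives $\|M'(\varpi^ju)\|<\delta$. Hence $\|gu\|\le|\varpi|^{1-j}$ for some $g\in\Gamma$. As $j$ is large, $\omega^{gA}\subset\omega[j-1]$, and so
$\omega(g)\omega_u=\rho(gu)\omega^{gA}\subset\omega[j-1]$.
Since $e_{K'}$ commutes with $\tG$, the space $e_{K'}\omega[j]$ lies in the $\tG$-span of $e_{K'}\omega[j-1]$ for all large $j$.
\end{proof}

\section{Self-dual lattice functions and a resolution}

\subsection{Good lattices}\label{sec:good}
Lattices in $V$ and $V'$ are $\fo_D$-lattices. We put $L^\sharp=\{v\in V\mid\inn vL\subset\fp_D\}$, and we call $L$ \emph{good} if $L^\sharp\fp_D\subset L\subset L^\sharp$. A lattice which is maximal subject to $L\subset L^\sharp$ is good.

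Let $\sX$ be the simplicial complex whose simplices are the chains of good lattices. It has finite dimension and it is locally finite, because a good lattice comparable with $L$ lies between $L^\sharp\fp_D$ and $L^\sharp$. The Gram matrices of good lattices lie in a compact set of non-degenerate $\epsilon$-Hermitian matrices, on which $\GL_n(\fo_D)$ has open orbits. Hence $G$ has finitely many orbits on simplices. The stabilizer $G_\sigma$ of a simplex is compact and open, and fixes its vertices.

We normalize the valuation of $D$ to be onto $\mathbb Z$. A lattice function is a decreasing left continuous family $(\sL_t)_{t\in\mathbb R}$ of lattices with $\sL_{t+1}=\sL_t\fp_D$. It is \emph{self-dual} if $(\sL_t)^\sharp=\sL_{(-t)^+}$. Restriction to $(0,\frac12]$ identifies self-dual lattice functions with decreasing left continuous step functions whose values are good lattices. Hence they are the points $x$ of $\sX$: the barycentric coordinate of $L$ is twice the length of $\{t\in(0,\frac12]\mid\sL_{x,t}=L\}$. The smallest and the largest vertex of the open simplex containing $x$ are $\sL_{x,1/2}$ and $\sL_{x,0^+}$. For $v\ne0$, the function $\nu_x(v)=\max\{t\mid v\in\sL_{x,t}\}$ is affine in $x$ on each simplex.

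Two lattice functions $x,y$ are split by a common basis, and the segment $[x,y]$ is obtained by interpolating linearly the values of $\nu$ on that basis \cite{BT}. Duality preserves segments, so $\sX$ is a convex subset of the extended building of $\GL_D(V)$. Its non-empty convex subsets are contractible. Using the common basis, we see that $\nu_x(v)$ is concave in $x$, and that
\begin{equation}\label{eq:conv}
\sL_{x,t}\cap\sL_{y,t}\subset\sL_{z,t}\subset\sL_{x,t}+\sL_{y,t}\qquad\text{for }z\in[x,y].
\end{equation}
For odd $p$ the space $\sX$ is the building of $G$, but we will not need this.

\subsection{}\label{sec:res}
Fix a lattice $L'\subset V'$ with $\psi(\frac12\tr_{D/k}(\fo_D\inn{L'}{L'}))=1$. If $L$ is good, then $\inn{L^\sharp}{L^\sharp}\subset\fo_D$, so $L^\sharp\otimes L'$ is isotropic. For a simplex $\sigma$ with largest vertex $L$, we set $A_\sigma=L\otimes L'$. If $\sigma'$ is a face of $\sigma$, then $\omega^{A_\sigma}\subset\omega^{A_{\sigma'}}$. Thus every subcomplex $\sY$ of $\sX$ has a chain complex
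\[
C_j(\sY)=\bigoplus_{\sigma\subset\sY,\ \dim\sigma=j}\omega^{A_\sigma},
\]
with the simplicial boundary $\partial$. Summation gives an augmentation $\varepsilon\colon C_0(\sY)\to\omega$, whose image we call $\Omega(\sY)$. We write $C_j=C_j(\sX)$ and $\Omega=\Omega(\sX)$. Each $C_j$ is a finite sum of representations compactly induced from the groups $\tG_\sigma$, so it is a finitely generated projective genuine $\tG$-module.

If $Q$ is a sublattice of a good lattice, we let $\sX^Q$ be the finite subcomplex spanned by the good lattices containing $Q$.

\begin{thm}\label{thm:res}
The complex $C_\bullet(\sX^Q)$ is a resolution of $\Omega\cap\omega^{Q\otimes L'}$. Consequently $C_\bullet$ is a projective resolution of $\Omega$.
\end{thm}

\begin{proof}
Put $\sY=\sX^Q$. For a good lattice $L$, let $L_Q=Q+(L\cap Q^\sharp)$. Its dual is $Q+(L^\sharp\cap Q^\sharp)$, so $L_Q$ is a vertex of $\sY$. The operator $e_{Q\otimes L'}$ commutes with $\rho((L\cap Q^\sharp)\otimes L')$, so it maps $\omega^{L\otimes L'}$ into $\omega^{L_Q\otimes L'}$. Hence $\Omega(\sY)=\Omega\cap\omega^{Q\otimes L'}$.

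We prove exactness with a Morse function, as in \cite{BB}. For $w\in W$, let $\sX(w)$ be the subcomplex spanned by the $L$ with $\psi(\inn{L\otimes L'}{w})=1$. By \eqref{eq:conv}, both $\sY$ and $\sX(w)$ are convex. Choose finitely many $v_i\in V\setminus\{0\}$ and $c_i>0$ such that the convex function $\varphi(x)=-\sum c_i\nu_x(v_i)$ is injective on the vertices of $\sY$. We order the vertices by $\varphi$. If $\sZ$ is a subcomplex of $\sY$, then $\sZ_{\le y}$ and $\sZ_{<y}$ denote the full subcomplexes of $\sZ$ on the indicated vertices. Since $\varphi$ is affine on simplices, they are deformation retracts of sublevel sets of $\varphi|_\sZ$. If $\sZ$ is convex, they are therefore contractible or empty.

By induction on $y$, it suffices to show that
\[
\overline C=C_\bullet(\sY_{\le y})/C_\bullet(\sY_{<y})\quad\text{is a resolution of}\quad\Omega(\sY_{\le y})/\Omega(\sY_{<y}).
\]
Let $L$ be the lattice of the vertex $y$ and let $B=L^\sharp\otimes L'$. Only simplices $\sigma$ containing $y$ occur in $\overline C$, and they satisfy $A_y\subset A_\sigma\subset B$. So $\overline C$ decomposes according to the characters $\xi$ of $B/A_y$. Let $\omega^\xi$ be the $\xi$-eigenspace of $B$ in $\omega$. Choose any $w$ with $\xi=\psi(\inn\cdot w)|_B$, and put $\sZ=\sY\cap\sX(w)$. The $\xi$-part of $\overline C$ is the chain complex of the pair $(\sZ_{\le y},\sZ_{<y})$ with coefficients in $\omega^\xi$. It is acyclic if $\sZ_{<y}$ is non-empty. Otherwise it is $\omega^\xi$ in degree $0$, and we call $\xi$ \emph{critical}. This property does not depend on $w$, since the complex does not.

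The homology of $\overline C$ is thus the sum of the critical $\omega^\xi$, in degree $0$. It maps onto $\Omega(\sY_{\le y})/\Omega(\sY_{<y})$. For injectivity, we check that the projection onto a critical $\omega^\xi$ kills $\omega^{A_z}$ for every vertex $z<y$. If it does not, then $\xi$ is trivial on $B\cap A_z$. We can then choose $w$ so that $z\in\sX(w)$, and $\xi$ is not critical.

The last assertion follows by taking the union over $Q$.
\end{proof}

\section{The Cauchy--Harish-Chandra integral}

\subsection{Mixed model}\label{sec:mixed}
Let $V=X\oplus V_c\oplus X^*$, where $X$ and $X^*$ are totally isotropic of dimension $d$ and orthogonal to $V_c$. Let $P=(\GL(X)\times G_c)N$ be the stabilizer of $X$. For $a\in\GL(X)$, we write $|a|$ for the modulus of $a$ on $X$. Then $\delta_P(a)=|a|^{n-d-1+2\eta}$.

Put $E=\Hom_D(X,V')$ and $W_c=V_c\otimes V'$, and let $\omega_c$ be the oscillator representation of $\Mp(W_c)$. We realize $\omega$ on the Schwartz space $\sS(E)\otimes\omega_c$. The group $\GL_k(E)\times\Mp(W_c)$ embeds in $\Mp(W)$ through its natural unitary action. In particular,
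\begin{equation}\label{eq:mixed}
(\omega(a,g_c,g')\phi)(x)=|a|^{n'/2}\,\omega_c(g_cg')\,\phi(g'^{-1}xa).
\end{equation}
We always identify the covers belonging to different dual pairs by means of \eqref{eq:mixed}, so no splitting characters will appear.

Suppose that $V'$ also has a decomposition $X'\oplus V_0'\oplus X'^*$ with $\dim X'=d$. We identify $X'$ with $X$ and write $P'=(\GL(X)\times G_0')N'$ for its stabilizer. The same construction gives $\omega_c=\sS(E')\otimes\omega_0$, where $E'=\Hom_D(X',V_c)$ and $\omega_0$ belongs to the pair $(G_c,G_0')$. With $n_c=\dim_DV_c$, we have
\begin{equation}\label{eq:delta}
\delta_P(a)\,\delta_{P'}(a)=|a|^{n'+n_c}.
\end{equation}

\subsection{}\label{sec:def}
We call $h\in G$ \emph{regular} if its commutant in $\End_D(V)$ is commutative and semisimple. Regular elements form an open set of full measure, also in the non-identity component of an orthogonal group. For such $h$, the $D[h]$-module $V$ is a sum of pairwise non-isomorphic simple modules. Let $V_c$ be the sum of the non-degenerate ones. The others form dual pairs $X_i,X_i^*$ of totally isotropic subspaces. We put $X=\bigoplus X_i$, and write $h=(a,h_c)$ as in Section~\ref{sec:mixed}. We call $h$ \emph{elliptic} if $X=0$. This means that $h$ stabilizes no non-zero totally isotropic subspace.

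Let $\Lambda\subset\GL(X)$ be the group of elements which act on each $X_i$ by a power of $\varpi$. It is discrete and cocompact in the centralizer $T$ of $h$. The measure in \eqref{eq:CHC} gives $T/\Lambda$ volume one, and orbital integrals are
\[
O(h,f)=\int_{G/\Lambda}f(ghg^{-1})\,dg .
\]

Choose lattices $\fe_i$ in $E_i=\Hom_D(X_i,V')$, and put $\fe=\bigoplus\fe_i$. The compact open set $\cF=\prod(\fe_i\setminus\varpi\fe_i)$ is a fundamental domain for $\Lambda$ in $\prod(E_i\setminus\{0\})$. The centralizer of $\Lambda$ in $\Mp(W)$ is $\prod\GL_k(E_i)\times\Mp(W_c)$, and on this group we have the distribution $\Phi\mapsto\tr(1_\cF\,\omega(\Phi))$. In \cite{Pr,LP1} it is written as an integral of the Weyl transform of $\omega(\Phi)$ over a quotient of $W$. We use its description as a trace, and normalize it so that no constant and no translation by $-1$ appear in \eqref{eq:CHC}. Its restriction to $h\tG'$, for $h\in\tG$ regular, is
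\begin{equation}\label{eq:Chc}
\Chc_h(\Psi)=\lim_K\ \tr\big(1_\cF\,e_K\,\omega(h)\,\omega(\Psi)\big).
\end{equation}
Here $K=K_j\times K_c$ shrinks to the identity, where $K_j\subset\prod\GL(\fe_i)$ is the congruence subgroup of level $j$ and $K_c\subset\Sp(W_c)$ is compact and open. The operator $1_\cF e_K$ has finite rank. We will see that the traces are eventually constant.

We record a simple observation:
\begin{equation}\label{eq:inj}
\text{if $x\in\cF$ and $g'x=xa$, then $x$ is injective with totally isotropic image.}
\end{equation}
Indeed, the kernel of $x$ is a sum of some of the $X_i$, and there is no non-zero module map from $X$ to $X^*$.

\subsection{}
Choose $K'$ so that $\Psi$ is bi-invariant under $K'$ and $K'\fe=\fe$. For $x\in\cF$, let $K'_x$ and $\fg'_x$ be the stabilizers of $x$. The set
\[
\Gamma_j(x)=\{g'\in\supp\Psi\mid g'^{-1}xa-x\in\varpi^j\fe\}
\]
is stable under right multiplication by $K'_x$. We fix a lattice model \eqref{eq:LM} of $\omega_c$.

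\begin{lemma}\label{lem:fin}
There are an integer $j_0$, a compact open subgroup $K_c$ and a finite set $U$ of indices such that
\[
p_u\,\omega_c(\kappa h_cg')\,e_{K'_x}\,p_u=0\qquad\text{for all }u\notin U,\ \kappa\in K_c,\ x\in\cF,\ g'\in\Gamma_{j_0}(x).
\]
\end{lemma}

\begin{proof}
Suppose the operator is non-zero and $\|u\|\ge1$. By Lemma~\ref{lem:mom}, $|\inn{Yu}{u}|\le c'\|Y\|\|u\|$ for $Y\in\fg'_x$. After multiplying $g'$ by an element of $K_x'$, we also have $p_u\omega_c(g)p_u\ne0$ for $g=\kappa h_cg'$. Since $\omega_c(g)\rho(u)=\rho(gu)\omega_c(g)$ and $g$ stays in a compact set, $gu-u$ is bounded.

If the lemma fails, we get a sequence of such data with $\|u\|\to\infty$, $\kappa\to1$ and $j_0\to\infty$. We rescale $u$ and pass to a limit. This gives $x\in\cF$, $g'\in G'$ and a non-zero $u\in\Hom_D(V_c,V')$ with $g'x=xa$ and $g'u=uh_c$. By \eqref{eq:inj}, $x$ is injective. The dimension of $\fg'_x$ is constant on injective maps, so $\inn{Yu}{u}=0$ for all $Y\in\fg'_x$.

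Put $X'=x(X)$. As modules over $D[g']$, the spaces $X'$ and $V'/X'^\perp$ are isomorphic to $X$ and $X^*$. They have no constituent in common with $V_c$. Hence $u(V_c)\subset X'^\perp$, and the induced map $u_0\colon V_c\to X'^\perp/X'$ is non-zero. Since $\fg_x'$ maps onto the Lie algebra of the isometry group of $X'^\perp/X'$, we have $M'(u_0)=0$. The image of $u_0^\star$ is then a non-zero $h_c$-stable totally isotropic subspace of $V_c$. This is impossible.
\end{proof}

Let $\mathsf T$ be the integral of $\omega_c(h_cg')$ against a right $K'_x$-invariant measure on $\Gamma_{j_0}(x)$. If $K_c$ and the lattice $B\subset W_c$ are small enough, then $p_ue_{K_c}=p_ue_B=p_u$ for $u\in U$. So the lemma gives
\begin{equation}\label{eq:tr}
\tr(e_{K_c}\mathsf T)=\tr(e_B\mathsf T)=\sum_u\tr(p_u\mathsf Tp_u),
\end{equation}
where the sum is finite. The required smallness does not depend on $x$ or on the measure.

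\begin{prop}\label{prop:desc}
The limit \eqref{eq:Chc} exists, and it has the following value.
\begin{enumerate}[(i)]
\item If $h$ is elliptic, then $\Chc_h(\Psi)=\sum_u\tr(p_u\,\omega(h)\omega(\Psi)\,p_u)$ in any lattice model of $\omega$.
\item If $V'$ has no totally isotropic subspace of dimension $d$, then $\Chc_h=0$. Otherwise
\[
\Chc_h(\Psi)=\frac{\delta_P(a)^{1/2}}{|\det(1-\Ad h\,|\,\fn)|}\int_{\GL(X)/\Lambda}\Chc^0_{h_c}\big(\Psi^{P'}(bab^{-1},\cdot)\big)\,db .
\]
Here $\Psi^{P'}$ is the normalized constant term of $\Psi$, and $\Chc^0$ refers to the pair $(G_c,G_0')$.
\end{enumerate}
\end{prop}

Part (i) is \eqref{eq:tr} with $X=0$. Part (ii) is proved in Appendix~\ref{app:desc}.

\section{Character correspondences I}

\subsection{}
Fix $\Psi$ and a good lattice $L_0$. By Proposition~\ref{prop:gen}, we may choose $L'$ in Section~\ref{sec:res} so small that $\omega^{L_0\otimes L'}$ contains a set of generators of $\omega^{K'}$. Then
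\[
\omega(\Psi)\,\omega\subset\omega^{K'}\subset\Omega .
\]
By Theorem~\ref{thm:res}, the restriction of $\omega(\Psi)$ to $\Omega$ lifts to a $\tG$-equivariant chain map $\Psi_\bullet$ of $C_\bullet$. Let $p_\sigma$ be the projection of $C_j$ onto the summand indexed by $\sigma$. For $g\in\tG$ we put
\begin{equation}\label{eq:f}
f(g)=\sum_{\sigma\in G\backslash\sX}\frac{(-1)^{\dim\sigma}}{\vol(G_\sigma)}\,\tr(p_\sigma\,g\,\Psi_{\dim\sigma}\,p_\sigma),
\end{equation}
where $\sigma$ runs over representatives of the orbits of simplices. This function is genuine, locally constant and compactly supported modulo $\bC^\times$.

\begin{lemma}\label{lem:spec}
If $\pi$ has finite length, then $\chi_{\EP(\pi)}(\Psi)=\chi_{\pi^\vee}(f)$.
\end{lemma}

\begin{proof}
The finite-dimensional complex $(C_\bullet\otimes\pi^\vee)_G$ computes $H_\bullet(G,\Omega\otimes\pi^\vee)$. As $\omega^{K'}$ is a direct summand of $\Omega$, this also shows that the $\Theta_i(\pi)$ are admissible and vanish for $i>\dim\sX$. Since $\omega(\Psi)$ factors through $\Omega$, it has the same trace on $\Theta_i(\pi)$ and on $H_i(G,\Omega\otimes\pi^\vee)$. So $\chi_{\EP(\pi)}(\Psi)$ is the alternating trace of $\Psi_\bullet$ on $(C_\bullet\otimes\pi^\vee)_G$.

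The maps $\vol(G_\sigma)^{-1}\int_Gp_\sigma g\otimes\pi^\vee(g)\,dg$ identify $(C_j\otimes\pi^\vee)_G$ with $\bigoplus_\sigma(\omega^{A_\sigma}\otimes\pi^\vee)^{G_\sigma}$. The diagonal block of $\Psi_j$ at $\sigma$ becomes $\vol(G_\sigma)^{-1}\int_G(p_\sigma g\Psi_jp_\sigma)\otimes\pi^\vee(g)\,dg$. Taking traces gives the lemma.
\end{proof}

\subsection{}
In this subsection $h$ is elliptic.

\begin{lemma}\label{lem:lat}
For each $c$, only finitely many good lattices $L$ satisfy $\varpi^ch(L_0\cap L)\subset L_0\cap L$.
\end{lemma}

\begin{proof}
The dual lattice $I=L_0^\sharp+L^\sharp$ satisfies $\varpi^ch^{-1}I\subset I$. Let $m\ge0$ be the least integer with $\varpi^mI\subset L_0^\sharp$, and choose $v\in\varpi^mI$ outside $\varpi L_0^\sharp$. The form takes values in $\fo_D$ on $L_0^\sharp$ and on $L^\sharp$, so $\inn II\subset\varpi^{-m}\fo_D$. Hence
\[
\inn{h^{-i}v}{h^{-j}v}\in\varpi^{m-c(i+j)}\fo_D\qquad(i,j\ge0).
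\]
If there are infinitely many $L$, then $m$ is unbounded. A limit $v_\infty\ne0$ of the vectors $v$ then generates an $h$-stable totally isotropic subspace, which is impossible.
\end{proof}

We use the lattice model for $A=L_0\otimes L'$. By a \emph{block} we mean a summand $\omega_u$ of $\omega$ or a summand $\omega^{A_\sigma}$ of $C_j$. For an endomorphism of $\omega$ or $C_j$ with finitely many non-zero diagonal blocks, $\Tr$ denotes the sum of their traces.

For a sublattice $Q$ of $L_0$ we put
\[
F_Q\,\omega=\omega^{Q\otimes L'},\qquad F_Q\,C_j=C_j(\sX^Q).
\]
Each block $z$ determines a lattice $Q(z)\subset L_0$ such that $F_Q$ is the sum of the blocks with $Q(z)\supset Q$. If $\sigma$ has smallest vertex $L$, then $Q(\sigma)=L_0\cap L$. We call a linear map between two of the spaces $\omega,C_0,C_1,\dots$ \emph{bounded} if, for some $c$, it maps $F_Q$ into $F_{\varpi^cQ}$ for all $Q$.

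The maps $\partial$ and $\varepsilon$ are bounded. So is $\omega(\Psi)$, because $\varpi^cL'\subset g'L'$ for some $c$ and all $g'\in\supp\Psi$. So is $\Psi_j$, because it is equivariant and there are finitely many orbits of simplices. On the other hand, $h$ maps $F_Q$ into $F_{\varpi^chQ}$ as soon as $\varpi^chL_0\subset L_0$ and $c\ge0$.

\begin{lemma}\label{lem:cyc}
Let $\mathcal V$ be $\omega$ or some $C_i$. If $\Phi_1\colon C_j\to\mathcal V$ and $\Phi_2\colon\mathcal V\to C_j$ are bounded, then $\Tr(h\Phi_2\Phi_1)$ and $\Tr(\Phi_1h\Phi_2)$ are defined and equal.
\end{lemma}

\begin{proof}
It suffices to show that only finitely many pairs of blocks $(\sigma,z)$ satisfy $p_z\Phi_1p_\sigma\ne0$ and $p_\sigma h\Phi_2p_z\neq0$. For such a pair,
\[
\varpi^{2c}hQ(\sigma)\subset\varpi^chQ(z)\subset Q(\sigma)
\]
with $c$ fixed. By Lemma~\ref{lem:lat} there are finitely many $\sigma$, and for each of them there are finitely many $z$.
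\end{proof}

\begin{prop}\label{prop:ell}
If $h$ is elliptic, then $O(h,f)=\Chc_h(\Psi)$.
\end{prop}

\begin{proof}
By equivariance, $\tr(p_\sigma g^{-1}hg\Psi_jp_\sigma)=\tr(p_{g\sigma}h\Psi_jp_{g\sigma})$. Integrating over $G$, we obtain
\[
O(h,f)=\sum_j(-1)^j\Tr(h\Psi_j).
\]
The operator $\omega(\Psi)$ maps the block $\omega_u$ into $\Omega\cap F_{\varpi^cQ(u)}\,\omega$. By Theorem~\ref{thm:res}, this map lifts to $F_{\varpi^cQ(u)}C_0$. Doing so for each block, we get a bounded map $S\colon\omega\to C_0$ with $\varepsilon S=\omega(\Psi)$.

We view $S\varepsilon$ as a chain map which is zero in positive degrees. It lifts the same endomorphism of $\Omega$ as $\Psi_\bullet$. Since every $F_QC_\bullet$ is a resolution, we can construct, degree by degree and block by block, bounded maps $H_j\colon C_j\to C_{j+1}$ with
\[
\Psi_\bullet-S\varepsilon=\partial H+H\partial .
\]
The element $h$ commutes with $\partial$ and $\varepsilon$. By Lemma~\ref{lem:cyc}, $\Tr(hH_j\partial)=\Tr(h\partial H_j)$, so these terms cancel in the alternating sum. The same lemma gives
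\[
O(h,f)=\Tr(hS\varepsilon)=\Tr(\varepsilon hS)=\Tr(\omega(h)\omega(\Psi)).
\]
This is $\Chc_h(\Psi)$ by Proposition~\ref{prop:desc}~(i).
\end{proof}

\section{Character correspondences II}

\subsection{}\label{sec:Kudla}
We keep the notation of Section~\ref{sec:mixed}, and recall Kudla's filtration (\cite{Ku}, \cite[Chapter~3]{MVW}). The module $r_P\,\omega$ has a filtration with graded pieces $J_0,\dots,J_d$, where $J_0$ is a submodule. The piece $J_j$ comes from the maps $x\in E$ with totally isotropic image and $j$-dimensional kernel, and it is zero if there are none. Otherwise it is obtained by normalized parabolic induction, to $\GL(X)$ and to $\tG'$, from
\begin{equation}\label{eq:J}
|\cdot|^{s+(j-1)/2}\otimes C_c^\infty(\GL_{d-j}(D))\otimes\omega_{(j)} .
\end{equation}
The first factor is a character of $\GL_j(D)$. The second is the regular representation of the two copies of $\GL_{d-j}(D)$ in $\GL(X)$ and $G'$. The third is the oscillator representation for $V_c$ and the complement of $d-j$ hyperbolic planes in $V'$. In particular $J_0=i_{P'}(C_c^\infty(\GL(X))\otimes\omega_0)$. No twist occurs in $J_0$ because of \eqref{eq:delta}.

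Let $\tau$ and $\pi_c$ be irreducible representations of $\GL(X)$ and $\tG_c$. By Shapiro's lemma,
\begin{equation}\label{eq:Sh}
H_i\big(G,\omega\otimes i_P(\tau\otimes\pi_c^\vee)\big)=H_i\big(\GL(X)\times G_c,\ r_P\,\omega\otimes\tau\otimes\pi_c^\vee\big).
\end{equation}
The piece $J_0$ contributes $i_{P'}(\tau\otimes\Theta_i(\pi_c))$, where the lift is taken for $(G_c,G_0')$. For $j>0$, the contribution of $J_j$ is induced from a tensor product, one factor of which is the homology of $\GL_j(D)$ with coefficients in a twisted Jacquet module of $\tau$. Its alternating sum is zero, because the center of $\GL_j(D)$ is not compact. We recover the induction formula of \cite{APS}:
\begin{equation}\label{eq:ind}
\EP\big(i_P(\tau^\vee\otimes\pi_c)\big)=i_{P'}\big(\tau\otimes\EP(\pi_c)\big).
\end{equation}
The right hand side is zero if $P'$ does not exist.

\subsection{Proof of Theorem~\ref{thm:main} for type~I pairs}
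We use two standard facts. First, characters of representations of finite length are locally integrable functions. Second, a compactly supported locally constant function whose trace vanishes in every irreducible representation has vanishing regular orbital integrals. See \cite{HC,Ka} for connected groups, \cite{Cl,KR} for disconnected groups and \cite{Li} for covers.

Let $f$ be given by \eqref{eq:f}, and let $h=(a,h_c)$ be regular. By Proposition~\ref{prop:ell}, we may assume $X\ne0$. Write $\Psi^{P'}$ as a finite sum $\sum\phi^{(i)}\otimes\Psi^{(i)}$ of products of functions on $\GL(X)$ and $\tG_0'$. The sum is empty if $P'$ does not exist. Let $f^{(i)}$ be the function on $\tG_c$ attached to $\Psi^{(i)}$ by \eqref{eq:f}. The trace of a function in an induced representation is the trace of its constant term in the inducing representation. So Lemma~\ref{lem:spec} and \eqref{eq:ind} give
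\[
\chi_{\tau\otimes\pi_c^\vee}(f^P)=\sum_i\chi_\tau(\phi^{(i)})\,\chi_{\pi_c^\vee}(f^{(i)})
\]
for all $\tau$ and $\pi_c$. Hence $f^P$ and $\sum\phi^{(i)}\otimes f^{(i)}$ have the same regular orbital integrals. By Harish-Chandra's descent formula,
\[
O(h,f)=\frac{\delta_P(a)^{1/2}}{|\det(1-\Ad h\,|\,\fn)|}\sum_iO(h_c,f^{(i)})\int_{\GL(X)/\Lambda}\phi^{(i)}(bab^{-1})\,db .
\]
Since $h_c$ is elliptic, $O(h_c,f^{(i)})=\Chc^0_{h_c}(\Psi^{(i)})$ by Proposition~\ref{prop:ell}. Now Proposition~\ref{prop:desc}~(ii) gives $O(h,f)=\Chc_h(\Psi)$. This proves (i).

The integral $\chi_{\pi^\vee}(f)=\int_Gf(g)\chi_\pi(g^{-1})\,dg$ converges absolutely. By (i), the Weyl integration formula turns it into \eqref{eq:CHC}. Lemma~\ref{lem:spec} now gives (ii). \qed

\medskip

Corollary~\ref{cor:main} follows from the theorem and Proposition~\ref{prop:van} in Appendix~\ref{app:van}.

\subsection{Type~II pairs}\label{sec:II}
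Let $D$ be any division algebra over $k$, let $G=\GL_D(V)$ and $G'=\GL_D(V')$, and put $E=\Hom_D(V,V')$. Then $\omega=\sS(E)$ with its natural unitary action. The definitions of Section~\ref{sec:def} apply with $X=V$ and $V_c=0$.

Let $Z\subset E$ be the open set of injective maps. If $n\le n'$, then $\sS(Z)=i_{P'}(C_c^\infty(G)\otimes\mathbf 1)$, where $P'$ has Levi factor $G\times\GL_{n'-n}(D)$. We let $f$ be the integral of $\Psi^{P'}$ over the second factor. If $n>n'$, we put $f=0$. The strata of smaller rank contribute nothing to $\EP(\pi)$, for the reason given in Section~\ref{sec:Kudla}. So $\chi_{\EP(\pi)}(\Psi)=\chi_{\pi^\vee}(f)$, as in \cite{APS}.

If $x\in\cF$ and $g'x=xh$, then $x\in Z$. Hence for large $j$ only a compact subset of $Z$ contributes to \eqref{eq:Chc}. Since $G'$ is transitive on $Z$, the operator $\omega(h)\omega(\Psi)$ has a locally constant kernel there, and $\Chc_h(\Psi)$ is the integral of its diagonal over $Z/\Lambda$. In the induced model this integral is $O(h,f)$, by the computation which gives the character of an induced representation. The theorem follows as before. \qed

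\subsection{Examples}\label{sec:ex}
We show that the higher terms are needed, even when the two ranks are equal.

1. Let $G=\mathrm{SL}_2$ and let $V'$ be an anisotropic plane. Evaluation at $0\in E$ gives a non-zero map from $\omega$ to the unitary principal series attached to the discriminant character of $V'$. This principal series is a sum $\pi^+\oplus\pi^-$ of two irreducible representations. Thus $\Theta_0(\pi^+)\oplus\Theta_0(\pi^-)\ne0$, whereas $\Chc_{\pi^+}+\Chc_{\pi^-}=0$ by \eqref{eq:ind}.

2. Let $G=G'=\GL_2(k)$ and let $\pi$ be trivial (c.f. \cite{APS}). By Section~\ref{sec:II}, $\Chc_\pi$ is the trivial character. For each line $\ell\subset V'$, integration over $\Hom(V,\ell)$ is a $G$-invariant functional on $\omega$. So $\Theta_0(\pi)$ has infinite dimension. Here the uncorrected identity fails for a representation which does occur in the correspondence.

We do not know a type~I pair with $\rank G\le\rank G'$ and an irreducible $\pi$ for which $\Theta_0(\pi)$ and a higher $\Theta_i(\pi)$ are both non-zero.

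\appendix

\section{Proof of Proposition~\ref{prop:desc}~(ii)}\label{app:desc}

\subsection{}
Fix a small lattice $B\subset W_c$, and put $t(g')=\tr(e_B\,\omega_c(h_cg'))$. This function is locally constant. The orbits of $K_j$ on $\cF$ are the sets $x+\varpi^j\fe$. By \eqref{eq:mixed} and \eqref{eq:tr}, for $j\ge\max(j_0,1)$ and $K_c$ small, the trace in \eqref{eq:Chc} is
\begin{equation}\label{eq:A1}
\frac{|a|^{n'/2}}{\vol(\varpi^j\fe)}\int_\cF\int_{\Gamma_j(x)}\Psi(g')\,t(g')\,dg'\,dx .
\end{equation}
If $P'$ does not exist, then \eqref{eq:inj} and compactness show that all $\Gamma_j(x)$ are empty for large $j$. We assume from now on that $P'$ exists.

Let $\fz\subset\fn$ consist of the elements which vanish on $X^\perp$. Its dual $\fz^*$ is the space of $(-\epsilon)$-Hermitian forms on $X$. Let $m(x)\in\fz^*$ be the pull-back by $x$ of the form on $V'$. On injective maps, $m$ is a submersion, and by Witt's theorem its fibers are $G'$-orbits. The fiber over $0$ is $G'/R$, where $R=G_0'N'$ is the stabilizer of the identification $x_0\colon X\to X'$. We have
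\[
m(g'^{-1}xa)-m(x)=(a^*-1)\,m(x),
\]
and $a^*-1$ is invertible on $\fz^*$. So $(g',x)\mapsto g'^{-1}xa-x$ is a submersion along its zero set. Therefore \eqref{eq:A1} is constant for large $j$, and its value is the integral against the pull-back of the delta function.

We evaluate this integral in two steps. Integration in $m(x)$ gives the factor $|\det(1-\Ad a\,|\,\fz)|^{-1}$ and restricts $x$ to the points $\gamma x_0$, $\gamma\in G'/R$. Integration in $g'$ then restricts $g'$ to $\gamma aR\gamma^{-1}$. With measures such that $dg'=d\gamma\,dr$, we get
\begin{equation}\label{eq:A2}
\Chc_h(\Psi)=\frac{|a|^{n'/2}}{|\det(1-\Ad a\,|\,\fz)|}\int_{\gamma x_0\in\cF}\int_R\Psi(\gamma ar\gamma^{-1})\,\tr\big(e_{\gamma^{-1}B}\,\omega_c(h_car)\big)\,dr\,d\gamma .
\end{equation}

\subsection{}
By \eqref{eq:tr}, the inner integral in \eqref{eq:A2} does not change if we replace $\gamma^{-1}B$ by any smaller lattice. We take one of the form $B_1\oplus B_0\oplus B_2$ in
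\[
W_c=(V_c\otimes X')\oplus(V_c\otimes V_0')\oplus(V_c\otimes X'^*).
\]
In the model $\omega_c=\sS(E')\otimes\omega_0$, the operator $e_{B_1}$ truncates to a lattice in $E'$, and $e_{B_2}$ averages over translations. The element $h_ca$ acts on $E'$ through $y\mapsto h_c^{-1}ya$. This is the transpose of $\Ad h$ on $\fn/\fz$, and its only fixed point is $0$. The group $N'$ acts pointwise on $E'$, by Heisenberg operators which depend continuously on $y$ and are trivial at $y=0$. We let $B_2$ shrink. For $r=g_0v$ in a compact subset of $G_0'N'$, the trace in \eqref{eq:A2} becomes
\[
\frac{|a|^{n_c/2}}{|\det(1-\Ad h\,|\,\fn/\fz)|}\,\tr\big(e_{B_0}\,\omega_0(h_cg_0)\big).
\]
For small $B_0$, integration of the last trace over $G_0'$ gives $\Chc^0_{h_c}$, again by \eqref{eq:tr}. Using \eqref{eq:delta}, we obtain
\[
\Chc_h(\Psi)=\frac{\delta_P(a)^{1/2}}{|\det(1-\Ad h\,|\,\fn)|}\int_{\gamma x_0\in\cF}\Chc^0_{h_c}\Big(g_0\mapsto\delta_{P'}(a)^{1/2}\int_{N'}\Psi(\gamma ag_0v\gamma^{-1})\,dv\Big)\,d\gamma .
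\]
Finally we use the Iwasawa decomposition and write $\gamma=\kappa b$, with $\kappa$ in a maximal compact subgroup and $b\in\GL(X)$. Then $d\gamma=\delta_{P'}(b)\,d\kappa\,db$, and the substitution $v\mapsto b^{-1}vb$ cancels $\delta_{P'}(b)$. The resulting integrand is invariant under $\Lambda$, and the condition $\gamma x_0\in\cF$ cuts out a fundamental domain. The integral over $\kappa$ and $N'$ is the constant term $\Psi^{P'}(bab^{-1},g_0)$. This is the formula of the proposition. \qed

\section{Vanishing of the higher lifts}\label{app:van}

\subsection{}
Vanishing results of the following kind are due to Chen and Zou \cite{CZ}. We include a short proof which covers all type~I pairs. Let $P_1\subset G$ be the stabilizer of an isotropic line. We call $t\in\mathbb R$ an \emph{exponent} of $\pi^\vee$ if $k^\times\subset\GL_1(D)$ has an eigencharacter of absolute value $|\cdot|^t$ on $r_{P_1}\pi^\vee$.

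\begin{prop}\label{prop:van}
Let $\pi$ be irreducible. If none of $-s,-s-1,-s-2,\dots$ is an exponent of $\pi^\vee$, then $\Theta_i(\pi)=0$ for $i>0$.
\end{prop}

By Casselman's criterion, the exponents of a tempered representation are non-negative, and those of a square integrable representation are positive. A supercuspidal representation has none. So the proposition applies in the three cases of Corollary~\ref{cor:main}.

\begin{proof}
Write the general linear factors of the cuspidal support of $\pi^\vee$ as $\tau_\alpha|\cdot|^{t_\alpha}$, with $\tau_\alpha$ unitary and $t_\alpha$ real. We first prove the vanishing when $s>|t_\alpha|$ for all $\alpha$, by induction on $n$. It is clear for supercuspidal $\pi$, which is projective. Otherwise $\pi^\vee$ embeds in some $I=i_P(\tau\otimes\pi_c^\vee)$ with $P$ proper. For $j>0$, the piece $J_j$ contributes no homology to \eqref{eq:Sh}, since by \eqref{eq:J} the center of $\GL_j(D)$ acts on the coefficients without trivial eigencharacter. By induction, $J_0$ contributes only in degree $0$. Hence, for $i>0$, the space $H_i(G,\omega\otimes\pi^\vee)$ is a quotient of $H_{i+1}(G,\omega\otimes(I/\pi^\vee))$. All constituents of $I$ have the same cuspidal support, so the vanishing follows by descending induction on $i$.

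In general, we add a hyperbolic plane to $V'$. This replaces $s$ by $s+1$. Let $\omega^+$ and $\Theta_i^+$ refer to the new pair, and let $P_1'$ be the stabilizer of an isotropic line in the plane. Kudla's filtration, with the roles of the two groups exchanged, gives
\[
0\to J\to r_{P_1'}\,\omega^+\to|\cdot|^{-s}\otimes\omega\to0 ,
\]
where $J$ is zero or induced from $C_c^\infty(\GL_1(D))\otimes\omega_c$ on $P_1$. We get exact sequences
\[
r_{P_1'}\Theta_i^+(\pi)\to|\cdot|^{-s}\otimes\Theta_i(\pi)\to H_{i-1}(G_c,\ \omega_c\otimes r_{P_1}\pi^\vee).
\]
The group $k^\times$ acts on the last term through its action on $r_{P_1}\pi^\vee$. Since $-s$ is not an exponent, the second map is zero. So $\Theta_i^+(\pi)=0$ implies $\Theta_i(\pi)=0$. After finitely many such steps we are in the case treated above.
\end{proof}

\end{document}
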